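\documentclass[10pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\mff}{\mathfrak{f}}
\newcommand{\mfm}{\mathfrak{m}}
\newcommand{\En}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\meas}{meas}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\supp}{supp}

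\begin{document}

\title[Dimension-free regularity for degenerate equations]
{Dimension-free regularity for stochastic degenerate parabolic equations and a conjecture of Lions, Perthame and Tadmor}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove space-time regularity for anisotropic degenerate parabolic equations with stochastic forcing, assuming only a sublevel set condition of order $\alpha$ on the symbol. Solutions lie in $W^{s,p}_{\loc}$ for every $s<1/p$, where $p=1+1/\alpha$ if $\alpha\le 1/2$ and $p=2$ otherwise. The order $1/p$ does not depend on the dimension and is optimal among solutions with finite entropy production. For entropy solutions of scalar conservation laws we obtain a strictly larger order in $L^1$. We also show that the order conjectured by Lions, Perthame and Tadmor fails for $C^2$ fluxes. In two dimensions our upper and lower bounds agree up to $O(\alpha^4)$.
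\end{abstract}

\maketitle

\section{Introduction}

We study the smoothing effect of the equation
\begin{equation}\label{d-p}
\pa_t u+\Div_x\mff(u)=\Div_x\bigl(a(u)\nabla_x u\bigr)+\sum_{\ell\ge1}b_\ell(t,x,u)\dot W_\ell
\quad\text{in }\R^{d+1}_+:=\R_+\times\R^d,
\end{equation}
where the $W_\ell$ are independent real Wiener processes. A compact interval $I\subset\R$ is fixed throughout, and the coefficients are subject to the following conditions:
\begin{itemize}
\item[({\bf a})] $f:=\mff'$ is locally Lipschitz.
\item[({\bf b})] $a$ is locally Lipschitz, symmetric and positive semidefinite.
\item[({\bf c})] The $b_\ell$ are continuous, and $B^2:=\sum_\ell b_\ell^2$ is bounded on $\R^{d+1}_+\times I$.
\end{itemize}

Since $a$ may vanish, shocks can form, and one works with entropy solutions. For their well-posedness, see \cite{Kr,CP,DHV,GH}. If $u$ is an entropy solution, then $h=\En_{\lambda<u}$ solves the kinetic equation
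\begin{equation}\label{kinetic}
\pa_th+f(\lambda)\cdot\nabla_xh-a(\lambda):\nabla_x^2h+\sum_\ell b_\ell\,\pa_\lambda h\,\dot W_\ell
=\pa_\lambda\bigl(\zeta+\tfrac12B^2\pa_\lambda h\bigr)
\end{equation}
with a nonnegative random measure $\zeta$. When $\zeta$ is allowed to change sign, we speak of a \emph{finite entropy solution} (Definition \ref{def}). The amount of smoothing is governed by the non-degeneracy condition
\begin{equation}\label{non-deg}
\sup_{\xi_0^2+|\tilde\xi|^2=1}\meas\Bigl\{\lambda\in I:\ |\xi_0+f(\lambda)\cdot\tilde\xi|^2+a(\lambda)\tilde\xi\cdot\tilde\xi\le\delta\Bigr\}\lesssim\delta^\alpha,\qquad\delta>0.
\end{equation}

Consider first scalar conservation laws, for which $a\equiv0$ and $B\equiv0$. Lions, Perthame and Tadmor \cite{LPT} proved that \eqref{non-deg} gives $u\in W^{s,1}_{\loc}$ for $s<\alpha/(1+\alpha)$, and they conjectured that the correct range is $s<2\alpha$. (Their non-degeneracy exponent is our $2\alpha$.) The conjectured range is known for several classes of fluxes in one dimension \cite{BGJ,CJJ,Ma}, and for smooth fluxes it cannot be enlarged \cite{Ju}; see \cite{CHJ} for recent work. Tadmor and Tao \cite{TT} and Gess and Lamy \cite{GL} improved on \cite{LPT} under additional conditions on $f'$. For polynomial fluxes of Burgers type, Crippa, Otto and Westdickenberg \cite{COW} reached the order $1/(k+2)$, where $k=1/(2\alpha)$. For finite entropy solutions with a uniformly convex flux in one dimension, Golse and Perthame \cite{GP} obtained $B^{1/3}_{3,\infty}$, which is optimal by De Lellis and Westdickenberg \cite{DW}.

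With diffusion, the estimates of \cite{TT} and their stochastic counterparts by Gess and Hofmanov\'a \cite{GH} require control of the $\lambda$-derivative of the symbol. Erceg, Karlsen and Mitrovi\'c \cite{EKM} removed this requirement, and theirs is the work closest to ours. Assuming \eqref{non-deg}, with $f,a\in C^1$ and Lipschitz noise coefficients, they show that the averages $\int h\rho\,d\lambda$, $\rho\in C^1_c(I)$, belong to $L^{q_*}(\Omega;W^{s,q_*}_{\loc})$ for
\begin{equation}\label{EKM}
s<\frac{\alpha}{6\alpha+12(d+4)},\qquad q_*=\frac{\alpha+2(d+4)}{\alpha+d+4}<2 .
\end{equation}

The aim of this paper is to find out how much regularity \eqref{non-deg} really yields. We write $u_I:=\int_I\En_{\lambda<u}\,d\lambda$, which up to a constant is the truncation of $u$ to $I$. Our main result is the following; Theorem \ref{t-regularity} is a more precise version.

\begin{theorem}\label{thm:main}
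Suppose that ({\bf a}), ({\bf b}), ({\bf c}) and \eqref{non-deg} hold, and set
\begin{equation}\label{p}
p=1+\frac1\alpha\quad\text{if }\alpha\le\frac12,\qquad p=2\quad\text{if }\alpha>\frac12 .
\end{equation}
Then every finite entropy solution of \eqref{d-p}, and in particular every entropy solution, satisfies
$$
u_I\in L^p\bigl(\Omega;W^{s,p}_{\loc}(\R^{d+1}_+)\bigr)\qquad\text{for all }0<s<\frac1p .
$$
If $\alpha\le1/2$ and $f\in C^{m-1,1}_{\loc}$ for an integer $m\ge1$, the same holds with
\begin{equation}\label{pm}
p=1+\frac1{2\alpha}+\max\Bigl\{1,\frac1{2\alpha m}\Bigr\}.
\end{equation}
\end{theorem}

\begin{remark}
The averages $\int h\rho\,d\lambda$ are Lipschitz functions of $u_I$, so Theorem \ref{thm:main} improves both exponents in \eqref{EKM}. For $\alpha\le1/2$ it extends the order $\alpha/(1+\alpha)$ of \cite{LPT} to equations with diffusion and noise, and it does so in $L^p$ with $p\ge3$, whereas \cite{LPT} gives an integrability exponent below $2$.
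\end{remark}

A single shock does not belong to $W^{1/p,p}_{\loc}$. The next theorem shows that nothing is gained by lowering the integrability either.

\begin{theorem}\label{thm:optimal}
Let $d\ge1$ and $\alpha>0$, let $p$ be given by \eqref{p}, and let $s>1/p$. There are a $C^2$ flux, constant coefficients $a$ and $b_\ell$, and an interval $I$ such that \eqref{non-deg} holds and some finite entropy solution has $u_I\notin W^{s,1}_{\loc}$. If $\alpha>1/2$, it can be taken to be an entropy solution.
\end{theorem}

For $\alpha\le1/2$ it remains to ask what the sign of $\zeta$ adds. For scalar conservation laws it adds something, but less than was conjectured.

\begin{theorem}\label{thm:scl}
Let $a\equiv0$ and $B\equiv0$.
\begin{itemize}
\item[i)] Suppose that ({\bf a}) and \eqref{non-deg} hold with $\alpha\le1/2$, and let $p$ be given by \eqref{p} or \eqref{pm}. In any dimension, every entropy solution with values in $I$ belongs to $W^{s,1}_{\loc}(\R^{d+1}_+)$ whenever $s>0$ and
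$$
s+2s^2<\frac1{p-2}.
$$
\item[ii)] Let $0<\alpha<1/2$, and suppose that
$$
d=1,\quad s>\frac{\alpha}{1-\alpha},\qquad\text{or}\qquad d=2,\quad s>\frac{\alpha}{1+\alpha-4\alpha^2}.
$$
Then there are a $C^2$ flux and an interval $I$ satisfying \eqref{non-deg}, and an entropy solution with values in $I$ that is not in $W^{s,1}_{\loc}(\R^{d+1}_+)$.
\end{itemize}
\end{theorem}

\begin{remark}
The range in i) extends beyond $1/p$, so it improves the exponent of \cite{LPT} with no further assumption on the flux. Both thresholds in ii) are smaller than $2\alpha$. Hence the conjecture of Lions, Perthame and Tadmor is false for $C^2$ fluxes, for every $\alpha<1/2$. For $d=2$, parts i) and ii) show that the best order valid for all $C^2$ fluxes is
$$
\alpha-\alpha^2+5\alpha^3+O(\alpha^4)\qquad\text{as }\alpha\to0.
$$
We do not determine it exactly, and the conjecture for $C^\infty$ fluxes remains open.
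\end{remark}

The proof of Theorem \ref{thm:main} estimates the measure of the set on which a translation makes $u$ cross a given interval of levels. Suppose that this measure is small for all translations in an ellipsoid. On a short window of levels, the kinetic equation is a constant coefficient equation, up to an error supported where $u$ takes values in that window. Among many disjoint windows, one has a small error, and a Liouville theorem then allows us to stretch the ellipsoid. We repeat this until the ellipsoid contains a ball of the desired size. The selection of a level carrying little mass is De Giorgi's; his method was applied to conservation laws by Silvestre \cite{Si}. The iteration starts from a crude estimate, which we prove by velocity averaging in the manner of \cite{LPT,TT}.

For Theorem \ref{thm:scl} i) we combine a local form of this estimate with the dissipation identity behind Perthame's proof of the $L^1$ contraction \cite{Pe}. The examples rest on the principle, made quantitative in one dimension by Marconi \cite{Ma}, that smoothing is controlled by the distance of the flux from affine functions.

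Section \ref{sec:background} introduces the solution concept and the notation. Section \ref{sec:regularity} proves Theorem \ref{thm:main}, and Section \ref{sec:scl} proves Theorem \ref{thm:scl}. Section \ref{sec:discussion} contains the proof of Theorem \ref{thm:optimal}, two applications and the remaining questions.

\section{Background material}\label{sec:background}

\subsection{Finite entropy solutions}
We put $n=d+1$, $z=(t,x)$ and $v(\lambda)=(1,f(\lambda))$, and we regard $a$ as an $n\times n$ matrix whose first row and column vanish. From now on $\nabla$ and $\Div$ act in $z$. The closed unit ball of $\R^n$ is $\BB$, and $U^\varrho=U+\varrho\BB$. The letter $Q$ denotes a compact subset of $\R^{d+1}_+$.

\begin{definition}\label{def}
A progressively measurable function $u$ is a finite entropy solution of \eqref{d-p} if there is a random signed measure $\zeta$, with $\E|\zeta|(Q\times I)<\infty$ for every $Q$, such that for each $\phi\in C_c^\infty(I^\circ)$,
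\begin{equation}\label{weak}
\Div\int_{-\infty}^u\phi\,v\,d\lambda-\nabla^2:\int_{-\infty}^u\phi\,a\,d\lambda=\mfm_\phi+\cN_\phi
\end{equation}
almost surely in the sense of distributions. Here
$$
\mfm_\phi=\tfrac12\phi'(u)B^2-\int\phi'(\lambda)\,\zeta(\cdot,d\lambda),\qquad
\cN_\phi(g)=\sum_\ell\iint g\,\phi(u)\,b_\ell\,dx\,dW_\ell ,
$$
and $b_\ell$, $B$ are evaluated at $(z,u(z))$.
\end{definition}

Equation \eqref{weak} is \eqref{kinetic} tested against $\phi$. Entropy solutions satisfy it with $\zeta\ge0$; see \cite{CP,GH} and \cite[Section 2.2]{EKM}. We fix a finite entropy solution and define, for $U\Subset\R^{d+1}_+$ and $J\subset I$,
$$
\mu_U(J)=\E|\zeta|(U\times J)+\E\int_UB^2\,\En_J(u)\,dz .
$$
Thus $\mu_U$ is a finite measure on $I$.

\subsection{The equation on a window}
A \emph{window} is an open interval $\cW\subset I$ of length $\eta$, together with a smooth probability density $\phi$ compactly supported in $\cW$. The density is always a rescaled copy of one of finitely many fixed profiles, so $|\phi|\lesssim\eta^{-1}$ and $|\phi'|\lesssim\eta^{-2}$. Set
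$$
H=\int_{-\infty}^u\phi\,d\lambda,\qquad\bar v=\int\phi v\,d\lambda,\qquad\bar a=\int\phi a\,d\lambda,\qquad L=\bar v\cdot\nabla-\bar a:\nabla^2 .
$$
Then \eqref{weak} becomes
\begin{equation}\label{window}
LH=\Div e_1+\nabla^2:e_2+\mfm_\phi+\cN_\phi,
\end{equation}
where $e_1=\int_{-\infty}^u\phi\,(\bar v-v)\,d\lambda$ and $e_2=\int_{-\infty}^u\phi\,(a-\bar a)\,d\lambda$. Both errors vanish unless $u\in\cW$, and $-\bar a\le e_2\le\bar a$. Moreover,
\begin{equation}\label{measure}
\E|\mfm_\phi|(U)\lesssim\eta^{-2}\mu_U(\cW).
\end{equation}
If $K$ is a Schwartz function and $|\varphi|\le\En_U$, the It\^o isometry and Young's inequality in $x$ give
\begin{equation}\label{noise}
\E\int_{\R^n}\bigl|\cN_\phi\bigl(\varphi K(\cdot-z)\bigr)\bigr|^2dz\lesssim\eta^{-2}\mu_U(\cW)\int_\R\|K(t,\cdot)\|_{L^1(\R^d)}^2\,dt .
\end{equation}

\subsection{Crossings and ellipsoids}
For a closed interval $J\subset I$ and $y\in\R^n$, let
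$$
\Gamma_U(J,y)=\int_U\PP\bigl(u(z)>\max J,\ u(z+y)\le\min J\bigr)\,dz .
$$
For a set $\cE\subset\R^n$ we write $\Gamma_U(J,\cE)=\sup_{y\in\cE}\Gamma_U(J,y)$. This quantity decreases when $J$ is enlarged. Let $J_-$, $J_0$, $J_+$ denote the three thirds of $J$ in increasing order. Comparing $u(z+y_+)$ with $\min J_+$, we find
\begin{equation}\label{subadd}
\Gamma_U(J,y_++y_-)\le\Gamma_U(J_+,y_+)+\Gamma_{U+y_+}(J_-,y_-).
\end{equation}
An \emph{ellipsoid} is a set $\cE=T\BB$ with $T$ symmetric and positive definite. Its shortest semi-axis has length $r_\cE$.

\subsection{A local non-degeneracy condition}
Suppose that $f\in C^{m-1,1}_{\loc}$; for $m=1$ this is just ({\bf a}). Given $k\ge0$, put
\begin{equation}\label{pk}
p=1+k+\max\{1,k/m\}.
\end{equation}
We shall use the following condition: there is $c_0>0$ such that, for every interval $J\subset I$ and every unit vector $\xi\in\R^n$,
\begin{equation}\label{Nk}
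\meas\bigl\{\lambda\in J:\ |v(\lambda)\cdot\xi|\le c_0|J|^k,\ \ a(\lambda)\xi\cdot\xi\le c_0|J|^{k+p}\bigr\}\le\tfrac12|J| .
\end{equation}

\begin{lemma}\label{l-Nk}
Condition \eqref{non-deg} implies \eqref{Nk} with $k=1/(2\alpha)$. If $\alpha>1/2$, it implies \eqref{Nk} with $k=0$ and $p=2$.
\end{lemma}

\begin{proof}
Let $k=1/(2\alpha)$. Since $p\ge k$, the set in \eqref{Nk} is contained in the set in \eqref{non-deg} with $\delta=Cc_0|J|^{2k}$. Its measure is therefore $\lesssim c_0^\alpha|J|$, and it suffices to take $c_0$ small.

Now let $\alpha>1/2$ and $k=0$. If $c_0$ is small and the set is nonempty, then $\xi=(\xi_0,\tilde\xi)$ has $|\tilde\xi|\gtrsim1$. Pick $\lambda_0\in J$ and put $\xi'=(-f(\lambda_0)\cdot\tilde\xi,\tilde\xi)$. On the set in question, $|v\cdot\xi'|^2+a\xi'\cdot\xi'\lesssim|J|^2$. Its measure is thus $\lesssim|J|^{2\alpha}$, which is at most $|J|/2$ for short intervals. Longer intervals are handled by subdividing them and decreasing $c_0$.
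\end{proof}

\section{The regularity result}\label{sec:regularity}

Throughout this section we assume ({\bf a}), ({\bf b}), ({\bf c}), condition \eqref{non-deg} for some $\alpha>0$, and condition \eqref{Nk} with $p$ as in \eqref{pk}. Four lemmas precede the main theorem. The first provides some positive regularity, whose size will not matter.

\begin{lemma}\label{l-crude}
There is $s_0\in(0,1)$ such that, for every $Q$ and all small $y$,
$$
\E\int_Q|u_I(z+y)-u_I(z)|\,dz\lesssim|y|^{s_0}.
$$
\end{lemma}

\begin{proof}
Let $\varphi$ be a smooth cutoff equal to one near $Q$, and let $\Delta_r$ be a Littlewood--Paley projection onto the frequencies $|\xi|\sim1/r$. After summing over dyadic $r$, it suffices to bound $\E\|\Delta_r(\varphi u_I)\|_{L^1+L^2}$ by a positive power of $r$.

Divide $I$ into equal windows $\cW_i$ of length $\eta\sim r^{1/4}$, so that $|u_I-\eta\sum_iH_i|\le\eta$. Put $\tau=r/\eta$. For one window, $e^{-sL}$ is convolution with the Gaussian law of mean $s\bar v$ and covariance $2s\bar a$. Let $P=\tau^{-1}\int_0^\tau e^{-sL}ds$. Then $(1-P)\Delta_r(\varphi H)=K*L(\varphi H)$, where $K$ is the kernel of $\int_0^\tau(1-s/\tau)e^{-sL}\Delta_r\,ds$.

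The operator $\bar a^{1/2}\nabla e^{-sL}$ has norm $\lesssim s^{-1/2}$ on $L^1$, and the time component of $\bar v$ equals $1$. Hence
\begin{gather*}
\|K\|_1\lesssim\tau,\qquad\|\nabla K\|_1\lesssim\tau/r,\qquad\|\bar a^{1/2}\nabla K\|_1\lesssim\sqrt\tau,\qquad\sup_t\|K(t,\cdot)\|_{L^1(\R^d)}\lesssim1,\\
\|\bar a^{1/2}\,\nabla^2K\,\bar a^{1/2}\|_1\lesssim\int_0^\tau\min\{s^{-1},r^{-2}\}\,ds\lesssim\log(1/r).
\end{gather*}
With $\mathsf V=\int_{-\infty}^u\phi v\,d\lambda$ and $\mathsf A=\int_{-\infty}^u\phi a\,d\lambda$, equation \eqref{weak} gives
\begin{align*}
L(\varphi H)={}&\Div(\varphi e_1)+\nabla^2:(\varphi e_2)+\varphi\,(\mfm_\phi+\cN_\phi)\\
&+\mathsf V\cdot\nabla\varphi+\mathsf A:\nabla^2\varphi-2\Div(\mathsf A\nabla\varphi).
\end{align*}
Here $|e_1|\lesssim\eta\En_\cW(u)$, $-\bar a\En_\cW(u)\le e_2\le\bar a\En_\cW(u)$ and $0\le\mathsf A\le\bar a$. Using \eqref{measure} and \eqref{noise} with $U=\supp\varphi$, we obtain
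$$
\E\|(1-P)\Delta_r(\varphi H)\|_{L^1+L^2}\lesssim\log(1/r)\,\E\int_U\En_\cW(u)\,dz+\frac{\tau}{\eta^2}\mu_U(\cW)+\frac{\sqrt\tau}\eta .
$$
Multiplied by $\eta$ and summed over the windows, this is
$$
\lesssim\eta\log(1/r)+\tau/\eta+\sqrt\tau/\eta\lesssim r^{1/8}.
$$

It remains to treat the terms $P_i\Delta_r(\varphi H_i)$. The symbols satisfy $|P_i(\xi)|\le\min\{1,2/(\tau|L_i(\xi)|)\}$. Fix $|\xi|\sim1/r$ and put $\xi'=\xi/|\xi|$. On a window with $|\bar v_i\cdot\xi'|\le\sqrt\eta$ and $\bar a_i\xi'\cdot\xi'\le\eta$, Lipschitz continuity gives $|v\cdot\xi'|^2+a\xi'\cdot\xi'\lesssim\eta$. By \eqref{non-deg}, such windows have total length $\lesssim\eta^\alpha$. For every other window, $\tau|L_i(\xi)|\gtrsim\eta^{-1/2}$. Thus $\eta\sum_i|P_i(\xi)|^2\lesssim\eta^\alpha+\eta$. By the Cauchy--Schwarz inequality and Plancherel's theorem,
$$
\Bigl\|\eta\sum_iP_i\Delta_r(\varphi H_i)\Bigr\|_2^2\lesssim\eta^\alpha+\eta ,
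$$
which completes the proof.
\end{proof}

The next lemma finds a window adapted to a given ellipsoid.

\begin{lemma}\label{l-window}
Let $J\subset I$ be an interval of length $\eps$, let $\mu$ be a finite measure on $J$, and let $\cE=T\BB$. Assume that $a\equiv0$ or $r_\cE\le\eps^p$. There is a window $\cW\subset J$ for which $X:=|T^{-1}\bar v|+\|T^{-1}\bar aT^{-1}\|$ satisfies
$$
X\ge\frac{\eps^k}{C_0r_\cE},\qquad\sup_\cW|T^{-1}v|\le C_0X,\qquad\frac{\mu(\cW)}{X\eta^2}\le C_0\,r_\cE\,\eps^{-p}\mu(J).
$$
The constant $C_0$ does not depend on $J$, $\mu$ or $\cE$.
\end{lemma}

\begin{proof}
The smooth probability densities that are compactly supported in $(0,1)$ and positive on $[\frac1{16},\frac{15}{16}]$ span $C_c^\infty(0,1)$. We may therefore fix $m$ of them, $\phi^1,\dots,\phi^m$, which form a basis of the dual of the polynomials of degree less than $m$. Every vector-valued polynomial $P$ of such degree satisfies $\sup_{[0,1]}|P|\lesssim\max_i|\int\phi^iP|$.

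Let $\xi$ be the direction of the shortest axis of $\cE$. Divide $J$ into equal open intervals of length $\eta\sim c_1\eps^{p-1-k}$, where $c_1$ is small. By \eqref{Nk}, at least a third of these intervals have the property that
\begin{equation}\label{good}
|v\cdot\xi|>c_0\eps^k\qquad\text{or}\qquad a\xi\cdot\xi>c_0\eps^{k+p}
\end{equation}
on a subset of measure at least $\eta/4$. Among them choose $\cW$ with $\mu(\cW)\le3\eta\mu(J)/\eps$. Equip it with the rescaled profile $\phi^i$ that maximizes $|T^{-1}\bar v|$.

On $\cW$, the function $v$ differs from a polynomial of degree less than $m$ by $O(\eta^m)=O(c_1\eps^k)$. Since $\|T^{-1}\|=1/r_\cE$, it follows that
\begin{equation}\label{taylor}
\sup_\cW|T^{-1}v|\le C|T^{-1}\bar v|+Cc_1\eps^k/r_\cE ,
\end{equation}
with $C$ independent of $c_1$. If the first alternative in \eqref{good} holds somewhere in $\cW$, the left side of \eqref{taylor} is at least $c_0\eps^k/r_\cE$. For small $c_1$ this gives $X\gtrsim\eps^k/r_\cE$. Otherwise the second alternative holds on a set of measure at least $\eta/8$ on which $\phi\gtrsim1/\eta$. Then
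$$
X\ge\bar a\xi\cdot\xi/r_\cE^2\gtrsim\eps^{k+p}/r_\cE^2\ge\eps^k/r_\cE .
$$
This proves the first bound. The second follows from \eqref{taylor}, and the third from the choice of $\cW$ and $\eta$.
\end{proof}

Fix a smooth probability density $\rho$ supported in $\frac12\BB$. Let $\mathcal K$ be the compact set of triples $(\mathsf v,G,w)$, where $\mathsf v,w\in\R^n$ and $G\ge0$ is a symmetric matrix, such that
$$
|\mathsf v|+\|G\|=1,\qquad|w|=1,\qquad w=s\mathsf v+G^{1/2}e\quad\text{for some }|s|\le2,\ |e|\le2 .
$$

\begin{lemma}\label{l-liouville}
For every $\Lambda\ge1$ there is $R\geq1$ with the following property. If $(\mathsf v,G,w)\in\mathcal K$ and $|\theta|\le\Lambda$, there is $\Phi\in C_c^\infty(\R^n)$, supported in $R\BB$ and with $\|\Phi\|_{C^2}\le R$, such that
\begin{equation}\label{approx}
\bigl\|-\mathsf v\cdot\nabla\Phi-G:\nabla^2\Phi-\rho(\cdot-\theta w)+\rho\bigr\|_{L^1}<\tfrac18 .
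\end{equation}
\end{lemma}

\begin{proof}
Suppose that $g\in L^\infty$ solves $\mathsf v\cdot\nabla g-G:\nabla^2g=0$. Then $\widehat g$ is supported in the set $\{\mathsf v\cdot\xi=0,\ G\xi=0\}$, which lies in $w^\perp$. If $\widehat\chi\in C_c^\infty$, then $\widehat{g*\chi}$ has finite order, so a power of $w\cdot\nabla$ annihilates $g*\chi$. Being bounded, $g*\chi$ is constant along $w$. Hence so is $g$, and $\int g\,(\rho(\cdot-\theta w)-\rho)=0$.

By the Hahn--Banach theorem, some $\Phi\in C_c^\infty$ satisfies \eqref{approx}. For fixed $\Phi$, this is an open condition on $(\mathsf v,G,w,\theta)$. By compactness, finitely many functions $\Phi$ suffice.
\end{proof}

We can now stretch an ellipsoid. Put $\iota=1$ if $a\equiv0$, and $\iota=1/2$ otherwise.

\begin{lemma}\label{l-growth}
For every $\Lambda\ge1$ there is $C_\Lambda\ge1$ with the following property. Let $J\subset I$ have length $\eps$, let $\cE$ be an ellipsoid, and let $U+C_\Lambda\cE\subset U'\Subset\R^{d+1}_+$. Assume that $a\equiv0$ or $C_\Lambda r_\cE\le\eps^p$. Then there is an ellipsoid $\cE'$ such that
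$$
|\cE'|\ge2^{-n}\Lambda|\cE|,\qquad\cE'\subset\cE+C_\Lambda(r_\cE\eps^{-k})^\iota\,\BB,
$$
and
$$
\Gamma_U(J,\cE')\le2\Gamma_{U'}(J_+,\cE)+2\Gamma_{U'}(J_-,\cE)+C_\Lambda r_\cE\,\eps^{-p}\mu_{U'}(J).
$$
\end{lemma}

\begin{proof}
Let $\cE=T\BB$, and let $R$ be given by Lemma \ref{l-liouville}. Divide $J_0$ into $M$ equal intervals, where $M$ will depend only on $\Lambda$ and the coefficients. Lemma \ref{l-window}, with $\mu=\mu_{U'}$, gives disjoint windows $\cW_j$ and numbers $X_j$. Put
$$
\mathsf v_j=T^{-1}\bar v_j/X_j,\qquad G_j=T^{-1}\bar a_jT^{-1}/X_j .
$$
If $|\mathsf v_j|\ge1/2$, let $w_j=\mathsf v_j/|\mathsf v_j|$. Otherwise let $w_j$ be a unit eigenvector of $G_j$ for its largest eigenvalue. In both cases $(\mathsf v_j,G_j,w_j)\in\mathcal K$, and
\begin{equation}\label{length}
|Tw_j|\le2|\bar v_j|/X_j+2(\|\bar a_j\|/X_j)^{1/2}\lesssim_M(r_\cE\eps^{-k})^\iota .
\end{equation}

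Cover the unit sphere by $N_\Lambda$ sets of diameter at most $(8\Lambda\|\nabla\rho\|_1)^{-1}$. One of them contains $w_j$ for all $j$ in a set $S$ of at least $M/N_\Lambda$ indices. Let $w$ be one of these vectors, and define
$$
\cE'=T\bigl\{y_0+\theta w:\ y_0\perp w,\ 4|y_0|^2+\theta^2/\Lambda^2\le1\bigr\}.
$$
This ellipsoid has the required volume, and \eqref{length} gives the required inclusion.

Fix a point $T(y_0+\theta w)$ of $\cE'$. For $j\in S$, let $\Phi_j$ be the function in Lemma \ref{l-liouville} for $(\mathsf v_j,G_j,w_j,\theta)$, and put $K_j=\Phi_j(T^{-1}\cdot)/\det T$. For $z\in U$, test \eqref{window} against $X_j^{-1}K_j(\cdot-z)$. We have
$$
|T^{-1}e_1|\le2C_0X_j,\qquad\|T^{-1}e_2T^{-1}\|\le X_j,\qquad0\le H_j\le1 .
$$
By \eqref{approx}, and since replacing $w_j$ by $w$ costs at most $1/8$, almost surely
\begin{equation}\label{tested}
\begin{split}
&\int\rho(y)\bigl[H_j(z+Ty)-H_j(z+\theta Tw+Ty)\bigr]dy\\
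&\qquad\le\frac14+C_1\int_{R\BB}\En_{\cW_j}\bigl(u(z+Ty)\bigr)\,dy+|Y_j(z)|+|Z_j(z)| .
\end{split}
\end{equation}
Here $Y_j$ and $Z_j$ are the values of $\mfm_{\phi_j}$ and $\cN_{\phi_j}$ on the test function. The constant $C_1$ depends on $C_0$ and $R$, but not on $M$. As the windows are disjoint, the integrals on the right sum to at most $|R\BB|$. We now fix $M\ge8C_1|R\BB|N_\Lambda$. Then, for each $z$ and each sample point, the second term on the right is at most $1/8$ for some $j\in S$.

Let $A_z$ be the event that $u(z)>\max J$ and $u(z+Ty_0+\theta Tw)\le\min J$. Define
\begin{align*}
\pi_+(z)&=\En_{A_z}\int\rho(y)\,\En\bigl\{u(z+Ty)\le\min J_+\bigr\}\,dy,\\
\pi_-(z)&=\En_{A_z}\int\rho(y)\,\En\bigl\{u(z+\theta Tw+Ty)>\max J_-\bigr\}\,dy .
\end{align*}
Since $|y|\le1/2$ and $|y_0-y|\le1$, we have $\E\int_U\pi_\pm\,dz\le\Gamma_{U'}(J_\pm,\cE)$. Each $H_j$ equals $1$ where $u>\min J_+$ and equals $0$ where $u\le\max J_-$. Hence, on $A_z$, the left side of \eqref{tested} is at least $1-\pi_+-\pi_-$. Consequently, either $\pi_++\pi_-\ge1/2$, or $|Y_j|+|Z_j|\ge1/8$ for some $j\in S$. Thus
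\begin{equation}\label{event}
\En_{A_z}\le2\pi_++2\pi_-+\sum_{j\in S}\bigl(16|Y_j|+256|Z_j|^2\bigr).
\end{equation}

By \eqref{measure}, $\E\int_U|Y_j|\,dz\lesssim_R\mu_{U'}(\cW_j)/(X_j\eta_j^2)$. To treat $Z_j$, let $e_0$ be the unit vector in the time direction. Then $\|K_j\|_1\lesssim_R1$ and $\|K_j(t,\cdot)\|_{L^1(\R^d)}\lesssim_R1/|Te_0|$. Moreover,
$$
1=\bar v_j\cdot e_0=T^{-1}\bar v_j\cdot Te_0\le X_j|Te_0| .
$$
Hence $\int\|K_j(t,\cdot)\|_{L^1(\R^d)}^2dt\lesssim_RX_j$, and \eqref{noise} gives the same bound for $\E\int_U|Z_j|^2dz$ as for $\E\int_U|Y_j|\,dz$. We integrate \eqref{event} and apply the third inequality of Lemma \ref{l-window} to conclude.
\end{proof}

We come to the main theorem. Together with Lemma \ref{l-Nk}, its second part gives Theorem \ref{thm:main}.

\begin{theorem}\label{t-regularity}
Under the assumptions of this section, let $u$ be a finite entropy solution.
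\begin{itemize}
\item[i)] Given $Q$, $\kappa\in(0,1)$ and $N\ge1$, there are $r_*,\varrho_*>0$ with the following property. Let $r\le r_*$, and let $J\subset I$ be an interval of length $\eps\ge r$. Suppose that $\varrho:=(r^{1-\kappa}\eps^{-k})^\iota\le\varrho_*$, and that $a\equiv0$ or $r^{1-\kappa}\le\eps^p$. Then, for every measurable $U\subset Q$,
\begin{equation}\label{local}
\Gamma_U(J,r\BB)\le r^{1-\kappa}\eps^{-p}\mu_{U^\varrho}(J)+r^N .
\end{equation}
\item[ii)] For every $s\in(0,1/p)$, $u_I\in L^p(\Omega;W^{s,p}_{\loc}(\R^{d+1}_+))$.
\end{itemize}
\end{theorem}

\begin{proof}
There are three steps. We choose the parameters, run an induction on a tree of intervals, and then sum over the levels.

\medskip
\noindent\textbf{Step I.}
Take $\varrho_*\le1$ such that $Q^{2\varrho_*}\subset\R^{d+1}_+$, and put $r_0=r^{(N+3)/s_0}$. For a constant $\Theta\geq2$, let $G$ be the least integer with $\Theta^Gr_0^n>1$. Then $G\le1+C\log(1/r)/\log\Theta$. We may therefore fix $\Theta$, independently of $r$, so large that
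\begin{equation}\label{depth}
(10\cdot3^p)^G\lesssim r^{-\kappa/4}.
\end{equation}
Set $\Lambda=2^n\Theta^{n+1}$. From here on, constants may depend on $\Lambda$, and $r$ is small.

Trisect $J$ repeatedly, $G$ times. We call the resulting intervals of length $3^{g-G}\eps$ the intervals of generation $g$, for $0\le g\le G$. The shortest ones have length $\eps_0=3^{-G}\eps\ge r^2$. With a large constant $C_2$, define
\begin{gather*}
U_g=U^{(1-g/G)\varrho},\qquad d_g=C_2(2^{g+1}-1)(r\eps_0^{-k})^\iota,\\
\gamma_g=C_25^g\bigl(r\eps_0^{-p}\mu_{U^\varrho}(J)+r^{N+1}\bigr).
\end{gather*}
By \eqref{depth}, we have $C_\Lambda d_G\le\varrho/G\le1$. If $a\not\equiv0$, we also have $C_\Lambda r\le\eps_0^p$.

\medskip
\noindent\textbf{Step II.}
We claim that for every interval $J'$ of generation $g$ there is an ellipsoid $\cE\subset d_g\BB$ such that $\Gamma_{U_g}(J',\cE)\le\gamma_g$ and
$$
r\BB\subset\cE\qquad\text{or}\qquad|\cE|\ge\Theta^g|r_0\BB| .
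$$
For $g=0$ we take $\cE=r_0\BB$. Indeed, Lemma \ref{l-crude} gives $\Gamma_{U_0}(J',\cE)\lesssim r_0^{s_0}/\eps_0\le r^{N+1}$.

Let $g\ge1$, and let $\cE_\pm$ be the ellipsoids attached to the outer thirds $J'_\pm$ of $J'$. If one of them contains $r\BB$, it serves for $J'$ as well. Otherwise both have volume at least $\Theta^{g-1}|r_0\BB|$, and there are two cases.

Suppose first that $\cE_+\not\subset\Theta\cE_-$. In coordinates in which $\cE_-$ is the unit ball, $\cE_+$ contains a vector of length $\Theta$. Hence $\cE_++\cE_-$ contains an ellipsoid $\cE$ of volume $\Theta|\cE_-|$. We have $\cE\subset2d_{g-1}\BB$, and \eqref{subadd} gives $\Gamma_{U_g}(J',\cE)\le2\gamma_{g-1}$.

Suppose next that $\cE_+\subset\Theta\cE_-$. Then $\Theta^{-1}\cE_+\subset\cE_+\cap\cE_-$, and this ellipsoid has a semi-axis shorter than $r$. We apply Lemma \ref{l-growth} to it, with the sets $U_g$ and $U_{g-1}$. The result is an ellipsoid $\cE\subset d_g\BB$ with $|\cE|\ge2^{-n}\Lambda\Theta^{-n}|\cE_+|=\Theta|\cE_+|$ and
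$$
\Gamma_{U_g}(J',\cE)\le4\gamma_{g-1}+C_\Lambda r\eps_0^{-p}\mu_{U^\varrho}(J)\le\gamma_g .
$$
This proves the claim.

For $g=G$ the volume alternative is impossible, because $\cE\subset\BB$ and $\Theta^Gr_0^n>1$. Hence $\Gamma_U(J,r\BB)\le\gamma_G$, and \eqref{local} follows from \eqref{depth}.

\medskip
\noindent\textbf{Step III.}
Let $r=|y|$ be small, and divide $I$ into intervals $J$ of length $\eps=2^{-i}|I|$. If $u_I(z)-u_I(z+y)>3\eps$, then $u(z)>\max J$ and $u(z+y)\le\min J$ for one of these intervals. If $\eps^p\ge r^{1-\kappa}$, part i) applies, since $k<p$ makes $\varrho$ small. Summing \eqref{local} over $J$, with $N=2$, gives
$$
\int_Q\PP\bigl(u_I(z)-u_I(z+y)>3\eps\bigr)\,dz\lesssim r^{1-\kappa}\eps^{-p}.
$$
Negative increments are treated by replacing $(z,y)$ with $(z+y,-y)$. Summing over $i$, and bounding the increments smaller than a multiple of $r^{(1-\kappa)/p}$ trivially, we obtain
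$$
\E\int_Q|u_I(z+y)-u_I(z)|^p\,dz\lesssim|y|^{1-\kappa}\log(1/|y|).
$$
Since $\kappa$ is arbitrary, ii) follows from the definition of the Sobolev--Slobodetskii norm.
\end{proof}

\section{Scalar conservation laws}\label{sec:scl}

In this section $a\equiv0$ and $B\equiv0$.

\subsection{Using the sign of the entropy production}

\begin{proof}[Proof of Theorem \ref{thm:scl} i)]
Here $p\ge3$ and $k=1/(2\alpha)\le p-2$. We have $v\cdot\nabla h=\pa_\lambda\zeta$, where $\zeta\ge0$ is supported in $\{\lambda\in I\}$.

Call $s>0$ \emph{admissible} if $\int_Q|u(z+y)-u(z)|\,dz\lesssim|y|^s$ for every $Q$. Admissible exponents exist by Lemma \ref{l-crude}. Let $s$ be one, let $0<\beta<1$, and suppose that
\begin{equation}\label{boot}
s\le s'<\min\Bigl\{\frac{1-\beta}{p-2},\ \frac{1+2\beta s}{p}\Bigr\}.
\end{equation}
We shall show that every exponent below $s'$ is admissible. Put $r=|y|$, $R=r^\beta$ and $\eps_*=r^{s'}$.

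\medskip
\noindent\textbf{Step I.}
Let $\psi_R$ be a smooth mollifier at scale $R$ whose profile is positive on $\frac12\BB$. Put
$$
\bar h=\psi_R*h,\qquad\nu_z=-\pa_\lambda\bar h(z,\cdot),\qquad M_z=(\psi_R*\zeta)(z,\cdot).
$$
Then $\nu_z$ is a probability measure, and $M_z'=v\cdot\nabla\bar h$. Thus $M_z$ is a nonnegative Lipschitz function supported in $I$. Since $h$ is monotone in $\lambda$, the measure $M_z''$ has total variation $\lesssim1/R$. Define
$$
\omega_z=\int\bar h(1-\bar h)\,d\lambda=\frac12\iint|\lambda-\lambda'|\,d\nu_z\,d\nu_z,\qquad D_z=\int M_z\,d\nu_z .
$$
An integration by parts in $\lambda$ gives
$$
\Div\int v\,\bar h(1-\bar h)\,d\lambda=\int(1-2\bar h)M_z'\,d\lambda=-2D_z .
$$
We test this identity with a fixed nonnegative cutoff. As $D_z\ge0$ and $s$ is admissible, we get
\begin{equation}\label{dissip}
\int_Q(\omega_z+D_z)\,dz\lesssim R^s\qquad\text{for every }Q.
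\end{equation}

\medskip
\noindent\textbf{Step II.}
Divide $I$ into intervals $J$ of length $\eps=2^{-i}|I|\ge\eps_*$. Let $J'$ be the $6\eps$-neighbourhood of $J$, and let $J''$ be the concentric interval three times as long as $J'$. On $J''$, the function $M_z$ differs from an affine function by at most $|J''|\,|M_z''|(J'')$. An affine function that is nonnegative on $J''$ varies by at most a factor $2$ on $J'$. Therefore
\begin{equation}\label{harnack}
\max_JM_z\le2\min_{J'}M_z+C\eps\,|M_z''|(J'').
\end{equation}

Let $Z_\eps=\{z':3\eps<u(z')-u(z'+y)\le6\eps\}$ and $U=z+\frac R4\BB$. For each $z'\in Z_\eps$ there is a $J$ such that $u(z')>\max J$, $u(z'+y)\le\min J$ and $u(z')\in J'$. The points of $U$ that belong to a given $J$ thus have measure at most
$$
\min\{CR^n\nu_z(J'),\ \Gamma_U(J,y)\}.
$$
Choose $\kappa$ so small that \eqref{boot} remains true with $1-\kappa$ in place of $1$. Then $\varrho=r^{1-\kappa}\eps^{-k}\le R/4$ for small $r$. With $\tau=r^{1-\kappa}\eps^{1-p}$, estimate \eqref{local} gives
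$$
\Gamma_U(J,y)\lesssim R^n\tau\max_JM_z+r^{n+3}.
$$
Put $D_{z,J}=\int_{J'}M_z\,d\nu_z$, so that $\nu_z(J')\min_{J'}M_z\le D_{z,J}$. By \eqref{harnack},
$$
R^{-n}|Z_\eps\cap U|\lesssim\sum_J\min\bigl\{\nu_z(J'),\sqrt{\tau D_{z,J}}\bigr\}+\frac{\tau\eps}R+r^2 .
$$

Let $\Lambda=20R^s/\eps_*$, which is at least $20$. For the $O(\Lambda)$ intervals within distance $\Lambda\eps$ of a median of $\nu_z$, we use the second entry of the minimum and the Cauchy--Schwarz inequality. For the other intervals we use the first entry and Markov's inequality. The sum is then $\lesssim\sqrt{\tau\Lambda D_z}+\omega_z/(\Lambda\eps)$. Now integrate in $z$ and use \eqref{dissip}. Since $p\ge3$ and $\eps\ge\eps_*$, we obtain
$$
\eps\,|Z_\eps\cap Q|\lesssim\bigl(r^{1-\kappa}\eps_*^{2-p}R^{2s}\bigr)^{1/2}+\eps_*+r^{1-\kappa}\eps_*^{3-p}R^{-1}\lesssim\eps_* ,
$$
where the last inequality is \eqref{boot}. Summing over $i$, and arguing symmetrically for negative increments, we find
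$$
\int_Q|u(z+y)-u(z)|\,dz\lesssim r^{s'}\log(1/r).
$$

\medskip
\noindent\textbf{Step III.}
Let $\bar s$ be the supremum of the admissible exponents, and suppose that $\bar s+2\bar s^2<1/(p-2)$. For $\beta=1-(p-2)\bar s\in(0,1)$ we have
$$
1+2\beta\bar s-p\bar s=1-(p-2)(\bar s+2\bar s^2)>0 .
$$
If $\beta$ is taken slightly smaller and $s$ is close to $\bar s$, then \eqref{boot} allows $s'>\bar s$. This is a contradiction, and the assertion follows.
\end{proof}

\subsection{A family of fluxes}
We need a curve that is non-degenerate at all small scales, even after the addition of a polynomial. Its construction uses Berman's idea of local nondeterminism \cite{Be}.

\begin{lemma}\label{l-curve}
Let $0<\theta<1$. There is $\Xi\in C^2([0,1];\R^2)$, with $\Xi=\Xi'=\Xi''=0$ at both endpoints, such that
$$
\meas\{x\in[0,1]:|\xi\cdot\Xi'(x)+P(x)|\le\eta\}\lesssim\eta^\theta
$$
uniformly in unit vectors $\xi$, polynomials $P$ of degree at most $4$, and $\eta>0$.
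\end{lemma}

\begin{proof}
Take $1<\beta<\min\{3/2,1/\theta\}$ and a planar Brownian motion $\mathsf B$. The process $w(x)=\int_0^x(x-y)^{\beta-1/2}d\mathsf B_y$ has $C^1$ paths. Conditionally on $\mathsf B$ up to time $x'<x$, the variable $\xi\cdot w(x)$ is Gaussian with standard deviation $c(x-x')^\beta$. For fixed $\xi$ and $P$, successive conditioning gives, for every integer $N$,
$$
\E\bigl(\meas\{|\xi\cdot w+P|\le2\eta\}\bigr)^N\le N!\Bigl(\int_0^1\min\{1,C\eta x^{-\beta}\}\,dx\Bigr)^N\lesssim_N\eta^{N/\beta}.
$$
The pairs $(\xi,P)$ with $\|P\|_\infty\le\eta^{-4}$ admit an $\eta^2$-net of cardinality $O(\eta^{-C})$. Take $N$ large, and use Markov's inequality and the Borel--Cantelli lemma. Almost surely, for all small dyadic $\eta$, the measure above is at most $\eta^\theta$ at every point of the net. Hence $\meas\{|\xi\cdot w+P|\le\eta\}\le\eta^\theta$ whenever $\|P\|_\infty\le\eta^{-4}$. For larger $P$, the Remez inequality gives $\meas\{|P|\le1+\|w\|_\infty\}\lesssim\|P\|_\infty^{-1/4}\le\eta$.

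Fix such a path. We obtain $\Xi$ by subtracting from $\int_0^xw$ the polynomial of degree at most $5$ that matches it to second order at $0$ and $1$.
\end{proof}

Let $0<\alpha<1/2$ and $\theta=2\alpha$, and fix $1<\gamma<1/\theta$. For $j\ge j_0$, with $j_0$ large, put
$$
\eps=2^{-j},\qquad J_j=[\eps,2\eps],\qquad N=\lceil\eps^{1-\gamma}\rceil,\qquad\delta=\frac\eps{2N}\sim\eps^\gamma,\qquad q=\delta^{\gamma-1}.
$$
The points $\lambda_i=3\eps/2+i\delta$, $|i|\le N$, divide $J_j$ into \emph{periods} $[\lambda_i,\lambda_{i+1}]$. A period is \emph{active} if $i$ is even and \emph{passive} if $i$ is odd. The dependence of these quantities on $j$ is suppressed. Let $I=[-2^{1-j_0},2^{1-j_0}]$.

\begin{lemma}\label{l-flux}
There is $F=(F_1,F_2)\in C^2(\R;\R^2)$ such that both $F$ and $F_1$ satisfy \eqref{non-deg} on $I$, and such that $F_1(0)=0$ and
\begin{equation}\label{F1}
0\le F_1\lesssim\delta^2,\qquad|F_1'|\lesssim\delta\quad\text{on }J_j,\qquad F_1(\lambda_i)=0 .
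\end{equation}
Moreover, for each active period there is a number $c_i$ with
\begin{equation}\label{F2}
|F_2(\lambda)-F_2(\lambda_i)-c_i(\lambda-\lambda_i)|\lesssim q^2F_1(\lambda),\qquad\lambda\in[\lambda_i,\lambda_{i+1}] .
\end{equation}
\end{lemma}

\begin{proof}
Let $G$ be the $1$-periodic $C^1$ function with $G(0)=G'(0)=0$, $G''=1$ on $(-\frac14,\frac14)$ and $G''=-1$ on $(\frac14,\frac34)$. Put
$$
G_q(x)=\frac1{2q}\int_{-q}^qG(x+y)\,dy-\frac{q^2}6 .
$$
This function is $C^2$ and piecewise cubic. It equals $x^2/2$ near $0$ and is comparable to $\dist(x,\mathbb Z)^2$. Also $|G_q''|=1$, except within distance $q$ of the two \emph{corners} $\frac14$ and $\frac34$ of each period.

Let $\chi$ be continuous and affine on each $J_j$, with $\chi(2^{-j})=1/j$. On $J_j$ set $F_1^0=\chi\,\delta^2G_q((\lambda-\lambda_0)/\delta)$. Define $F_2^0$ by $F_2^0(0)=(F_2^0)'(0)=0$ and
$$
(F_2^0)''=0\ \text{ on active periods},\qquad(F_2^0)''=j^{-1}x(1-x)\ \text{ on passive periods},
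$$
where $x\in[0,1]$ is the relative position in the period. On active periods $(F_2^0)'$ equals a constant $c_i$, and $c_{i+2}-c_i=\delta/(6j)$.

Next we divide the periods into \emph{cells} $S$. A passive period is a single cell, of rank $l=1$. In an active period, for each $l\ge1$, we divide each of the pieces $x\in[2^{-l-1},2^{-l}]$ and $1-x\in[2^{-l-1},2^{-l}]$ into $\lceil1/q\rceil$ equal cells of rank $l$. These have length $\sim2^{-l}q\delta$. With a small constant $c>0$, define on each cell
$$
F(\lambda)=F^0(\lambda)+\frac c{jl}\,|S|^2\,\Xi\Bigl(\frac{\lambda-\min S}{|S|}\Bigr).
$$
The factors $1/l$ and $1/j$ make $F''$ continuous at the points where cells accumulate, and $F'(0)=F''(0)=0$. We extend $F$ evenly to $I$, and then to a $C^2$ function on $\R$.

Let $D$ denote the distance from $\lambda$ to the endpoints of its period. Then $F_1^0\sim D^2/j$. The perturbation is $O(cD^2/j)$ on passive periods and $O(cq^2D^2/j)$ on active ones. For small $c$, this gives \eqref{F1} and \eqref{F2}.

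To verify \eqref{non-deg}, it suffices to prove that $\meas\{|g|\le\eta\}\lesssim\eta^\theta$ on $I\cap\R_+$, where $g=\xi_0+\xi\cdot F'$ and $|\xi|=1$. The case $\xi=(\pm1,0)$ then covers $F_1$. On a cell, $(F^0)'$ consists of at most five cubic pieces. Hence Lemma \ref{l-curve} yields
\begin{equation}\label{cell}
\meas\{\lambda\in S:|g|\le\eta\}\lesssim|S|\,\bigl(jl\eta/|S|\bigr)^\theta .
\end{equation}
We claim that
\begin{equation}\label{Jj}
\meas\{\lambda\in J_j:|g|\le\eta\}\lesssim\eps\,(j\eta/\delta)^\theta+\delta\,(j\eta/\delta^\gamma)^\theta .
\end{equation}
This is trivial if $j\eta>\delta$, so assume that $j\eta\le\delta$. By \eqref{cell}, the passive periods contribute at most a multiple of the first term. For the active periods there are two cases.

If $|\xi_1|\ge1/2$, then $|g'|\gtrsim1/j$, with constant sign, on each of the three intervals that remain when the $q\delta$-neighbourhoods of the corners are removed. These neighbourhoods meet $O(1)$ cells, of length $\sim q\delta$ and bounded rank. Each active period thus contributes
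$$
\lesssim j\eta+q\delta\,(j\eta/q\delta)^\theta\lesssim\delta\,(j\eta/\delta)^\theta,
$$
and the total is again bounded by the first term.

If $|\xi_2|\ge1/2$, only $O(1)$ active periods meet $\{|g|\le\eta\}$, because $|F'-(0,c_i)|\lesssim\delta/j$ on them. By \eqref{cell}, each contributes
$$
\lesssim\sum_l2^{-l}\delta\,\bigl(jl2^l\eta/q\delta\bigr)^\theta\lesssim\delta\,(j\eta/\delta^\gamma)^\theta .
$$
This proves \eqref{Jj}. Its right side is $\lesssim j^\theta2^{-j(1-\gamma\theta)}\eta^\theta$, which is summable in $j$.
\end{proof}

\subsection{The counterexamples}

\begin{proof}[Proof of Theorem \ref{thm:scl} ii)]
We construct the solutions for $0<t<1$; they are then continued by Kru\v zkov's theorem \cite{Kr}. We use the fact that a function in $W^{s,1}_{\loc}$ has increments of size $O(|y|^s)$ in $L^1(Q)$. For $j>j_0$, let $X_j=(\frac1{j+1},\frac1j)$.

\medskip
\noindent\textbf{Step I.}
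Let $d=1$ and $\mff=F_1$. Fix $j$. By \eqref{F1}, $F_1\le C_3\delta^2$ on $J_j$. Put $\ell=8C_3\delta/N^2$. A \emph{tooth} consists of $2N+1$ consecutive intervals of length $\ell$, called plateaus, which carry the values $\lambda_{-N},\dots,\lambda_N$ from left to right. Take an initial datum that consists of as many consecutive teeth as fit in the middle third of $X_j$, and equals $\lambda_0$ elsewhere. Let $u_j$ be the corresponding entropy solution. It takes values in $J_j$, where the speed of propagation is $O(\delta)$. Hence $u_j=\lambda_0$ near $\pa X_j$ for $t\le1$.

We claim that for $t\le1$, $u_j$ keeps the value $\lambda_i$ on every plateau with $|i|\le N/2$. The function $w$ with $w_x=u_j$ and $w_t=-F_1(u_j)$ is the viscosity solution of $w_t+F_1(w_x)=0$, by the equivalence of entropy and viscosity solutions in one dimension \cite{KR}. Writing $w_0=w(0,\cdot)$, we have
$$
w_0-C_3\delta^2t\le w\le w_0 .
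$$
On a tooth, $w_0$ is convex. Let $w^i$ be the affine function that agrees with $w_0$ on plateau $i$. It is a stationary solution, because $F_1(\lambda_i)=0$. At both ends of the tooth, $w_0-w^i\ge\delta\ell N^2/8=C_3\delta^2$. Thus $w^i\le w$ on the parabolic boundary of the tooth for $t\le1$, and by the comparison principle also inside. On plateau $i$ this forces $w=w^i$, which proves the claim.

Define $u=u_j$ on $X_j$ and $u=0$ for $x\le0$, and let $u$ equal the midpoint of $J_{j_0+1}$ for $x\ge1/(j_0+1)$. Between two slabs, $u$ jumps upward from one zero of $F_1$ to another. Since $F_1\ge0$, this is an admissible stationary shock. If the solution is replaced by $0$ on all slabs beyond a given one, we therefore obtain an entropy solution. The function $u$ is the $L^1_{\loc}$ limit of these solutions, so it is an entropy solution too.

Translate in $x$ by $y=\lfloor N/4\rfloor\ell\sim\eps^{2\gamma-1}$. On the plateaus with $|i|\le N/4$, which fill a fixed fraction of $X_j$, this changes $u$ by $\lfloor N/4\rfloor\delta\sim\eps$. If $u\in W^{s,1}_{\loc}$, then $j^{-2}\eps\lesssim\eps^{s(2\gamma-1)}$ for all $j$, and so $s\le1/(2\gamma-1)$. As $\gamma\uparrow1/(2\alpha)$, this bound tends to $\alpha/(1-\alpha)$.

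\medskip
\noindent\textbf{Step II.}
Let $d=2$ and $\mff=F$. The solution of Step I, viewed as a function of $(t,x_1)$, is still an entropy solution. For every even $i$ with $|i|+1\le N/2$, each tooth contains a stationary shock $\{x_1=\bar x\}$ from $\lambda_i$ to $\lambda_{i+1}$. We replace each of these shocks by the corrugated surface
$$
x_1=\bar x+\psi(x_2-c_it),\qquad\psi(\sigma)=\frac\ell4\sin\frac{\pi\sigma}r,\qquad r=C_4\ell q^2,
$$
which stays within the two adjacent plateaus. Its normal $(c_i\psi',1,-\psi')$ points towards the larger state. The Rankine--Hugoniot and entropy conditions require that
$$
F_1(\lambda)-\psi'\,\bigl[F_2(\lambda)-F_2(\lambda_i)-c_i(\lambda-\lambda_i)\bigr]\ge0\quad\text{on }[\lambda_i,\lambda_{i+1}],
$$
with equality at $\lambda_{i+1}$. Since $|\psi'|\le1/(C_4q^2)$, both conditions follow from \eqref{F1} and \eqref{F2} when $C_4$ is large. The modified function $u$ is thus an entropy solution.

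Translation by $r$ in $x_2$ reverses the sign of $\psi$. It therefore changes $u$ by $\delta$ on a fixed fraction of the slab $\{x_1\in X_j\}$. Moreover,
$$
r\sim\delta^3\eps^{-2}q^2\sim\delta^{1+2\gamma-2/\gamma}.
$$
If $u\in W^{s,1}_{\loc}$, then $j^{-2}\delta\lesssim r^s$ for all $j$, and so $s\le(1+2\gamma-2/\gamma)^{-1}$. As $\gamma\uparrow1/(2\alpha)$, this bound tends to $\alpha/(1+\alpha-4\alpha^2)$.
\end{proof}

\section{Discussion}\label{sec:discussion}

\subsection*{(i) Optimality of Theorem \ref{thm:main}}
An example in a lower dimension extends to any $d$. We let the solution be independent of the new variables and add the Laplacian in those variables, which preserves \eqref{non-deg}. In particular, the second bound in Theorem \ref{thm:scl} ii) applies to entropy solutions of \eqref{d-p} for all $d\ge2$.

\begin{proof}[Proof of Theorem \ref{thm:optimal}]
We may assume that $d=1$.

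For $\alpha<1/2$, take $a=0$, $B=0$ and the flux $F_1$ of Lemma \ref{l-flux}. Let $u=u(x)$ alternate between the values $\eps$ and $2\eps$ on equal intervals of length $r\sim\eps\delta^2$ that fill $X_j$. Put $u=0$ for $x\le0$ and $u=2^{-j_0}$ for $x\ge1/(j_0+1)$. Then $F_1(u)\equiv0$, so \eqref{kinetic} holds with $\zeta=F_1(\lambda)\pa_xh$. The mass of $\zeta$ per unit time is
$$
\lesssim\sum_j\eps\delta^2\,j^{-2}/r<\infty .
$$
Translation by $r\sim\eps^{1+2\gamma}$ changes $u$ by $\eps$ on most of $X_j$. Hence $u\notin W^{s,1}_{\loc}$ for $s>1/(1+2\gamma)$. This bound tends to $\alpha/(1+\alpha)$ as $\gamma\uparrow1/(2\alpha)$.

For $\alpha=1/2$, we use Burgers' equation, as in \cite{DW}. Fill $X_j$ with intervals of length $\sim\eps^3$ that alternately carry the values $0$ and $\eps=2^{-j}$, and put $u=0$ outside the slabs. Let the pattern in $X_j$ travel with speed $\eps/2$. The patterns never meet, and each jump contributes $O(\eps^3)$ per unit time to $|\zeta|$. We obtain a finite entropy solution that is not in $W^{s,1}_{\loc}$ for any $s>1/3$.

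For $\alpha>1/2$, take $\mff=0$, $a=1$, $I=[-1,1]$ and a single noise coefficient $b_1=1$. Condition \eqref{non-deg} holds for every $\alpha$, and $u=W_1(t)$ is an entropy solution. Almost surely, Brownian motion belongs to $W^{s,1}$ on no interval when $s>1/2$.
\end{proof}

\subsection*{(ii) Two applications}
The first application is the equation treated in \cite[Section 4]{EKM}, written in rotated coordinates and now with noise.

\begin{corollary}
Let $l,l'\ge1$ be integers, and suppose that ({\bf c}) holds. Every entropy solution of
$$
\pa_tu+\pa_{x_1}\frac{u^{l+1}}{l+1}-\pa_{x_2}^2\frac{|u|^{l'}u}{l'+1}=\sum_\ell b_\ell(t,x,u)\dot W_\ell
$$
satisfies $u_I\in L^p(\Omega;W^{s,p}_{\loc})$ for $p=\max\{l+2,\ 1+l'/2\}$ and all $s<1/p$.
\end{corollary}

\begin{proof}
Take $k=p-2$ and $m\ge k$, so that \eqref{pk} holds. If $|\xi_2|\ge1/2$, the set in \eqref{Nk} has measure $\lesssim(c_0|J|^{2k+2})^{1/l'}$. Otherwise $\xi_0^2+\xi_1^2\ge3/4$, and its measure is $\lesssim(c_0|J|^k)^{1/l}$. Since $2k+2\ge l'$ and $k\ge l$, condition \eqref{Nk} holds for small $c_0$. The same two cases give \eqref{non-deg} with $\alpha=\min\{1/(2l),1/l'\}$, and Theorem \ref{t-regularity} applies.
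\end{proof}

For $l=l'=1$ this gives every order below $1/3$, in $L^3$. The orders obtained in \cite{EKM} for this equation without noise are $1/75$ and, by a variant of the argument, $1/39$.

The second application is the Burgers flux $f(\lambda)=(\lambda,\lambda^2,\dots,\lambda^d)$, for which $2\alpha=1/d$. By \eqref{pm}, bounded finite entropy solutions lie in $W^{s,d+2}_{\loc}$ for all $s<1/(d+2)$. Apart from the endpoint, this extends the estimate of \cite{GP} to every dimension. By Theorem \ref{thm:scl}, bounded entropy solutions lie in $W^{s,1}_{\loc}$ whenever $s+2s^2<1/d$. For $d=2$, the order rises from $1/4$ to $(\sqrt5-1)/4$.

\subsection*{(iii) What remains open}
Theorems \ref{thm:main} and \ref{thm:optimal} determine the optimal order for finite entropy solutions for every $\alpha$, and for entropy solutions when $\alpha>1/2$. For entropy solutions with $\alpha<1/2$, a gap remains. For general equations \eqref{d-p} with $d\ge2$, the best order lies between $\alpha/(1+\alpha)$ and $\alpha/(1+\alpha-4\alpha^2)$. For scalar conservation laws in two dimensions, Theorem \ref{thm:scl} narrows the gap to $O(\alpha^4)$. The fluxes in Lemma \ref{l-flux} have infinitely many inflection points, so our examples do not decide whether the order $2\alpha$ is attained for $C^\infty$ fluxes in several dimensions.

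\end{document}
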